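\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{The}{Theorem}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\lip}{{\rm Lip}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\gain}{gain}

\begin{document}

\title[Exponential mixing implies exponential large deviations]{Exponential mixing implies exponential large deviations for conservative sequential dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider sequences of $C^{1+\alpha}$ maps of a closed manifold that preserve a volume and lose memory exponentially fast. Without any hyperbolicity assumption, we prove that an ergodic average of length $n$ of H\"older observables deviates from its mean by more than $t$ with probability at most $2\exp(-ct^pn)$. In particular, every exponentially mixing conservative diffeomorphism has exponential large deviations. We give applications to the empirical measure, to Ruelle's inequality and to separately Lipschitz observables.
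\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A sequential dynamical system is obtained by composing maps $T_1,T_2,\dots$ of a space into itself, and describes an evolution whose rule varies with time. Its basic statistical property is loss of memory: smooth initial densities become indistinguishable as they are transported. For a single measure-preserving map, this is decay of correlations. An exponential rate is known for compositions of expanding maps \cite{CR,OSY} and of dispersing billiards \cite{SYZ}, among others.

Concentration inequalities bound the probability that a function of a finite piece of orbit is far from its mean. They were proved for piecewise expanding interval maps in \cite{CMS} and for Young towers in \cite{CG}; see the survey \cite{Ch}. Aimino and Rousseau \cite{AR} obtained them for sequential interval maps with exponential loss of memory in the BV norm, and \cite{KL} treats sequential intermittent maps. For ergodic sums, exponential large deviations are known for uniformly hyperbolic systems \cite{Ki,Y}, for towers with exponential tails \cite{MN,RY} and for classes of partially hyperbolic systems \cite{Do}.

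All these proofs use more than a rate of mixing. Some rely on a hyperbolic structure. Others, like the general results of \cite{AFLV,Me}, require decay of correlations against all bounded or all integrable observables, which no invertible map satisfies. Exponential decay for pairs of H\"older observables gives a variance estimate, hence the bound $C/(t^2n)$ for a deviation of size $t$. To our knowledge, nothing better was known for general smooth conservative systems. On the qualitative side, Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that exponentially mixing conservative $C^{1+\alpha}$ diffeomorphisms are Bernoulli. The relations between the various statistical properties of smooth systems are discussed there and in \cite{DDKN}.

In this paper we show that the rate of mixing is enough. For conservative $C^{1+\alpha}$ sequential systems in any dimension, invertible or not, exponential loss of memory implies the bound
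\[
2\exp(-c\,t^p n)
\]
for all $n$ and $t$ (Theorem \ref{th:main}). We assume no invariant cone, splitting or tower, and nothing on the Lyapunov exponents. The result is new already for a single diffeomorphism. It has two limitations compared with the inequalities available in the expanding case. The exponent $p$ depends on the system, and we do not obtain $p=2$. For general separately Lipschitz observables, our bound has an additional term, which measures abnormally slow volume growth (Theorem \ref{th:K}).

The proof uses the operator $D$ obtained by linearizing the equations $x_j=T_j(x_{j-1})$ along an orbit. Where $D$ has a right inverse of norm $\Gamma$, a random perturbation of size $\Gamma^{-C}$ does not change the law of the orbit at a slightly coarser resolution. By mixing, two pieces of orbit separated by a time $C\log\Gamma$ can then be treated as independent. We have no useful bound on the probability that $\Gamma$ is large. However $\det DD^*\ge1$, and this forces the obstructions to invertibility to satisfy a Carleson packing condition along \emph{every} orbit. Hence every set of times of positive density contains a subset of positive density that can be decoupled.

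Some ingredients are borrowed. Right inverses of $D$ are the classical tool of finite-time shadowing \cite{CP}. The use of a determinant to limit the small singular values parallels the argument of Craig and Simon \cite{CS} for the density of states. Decoupling on a Cantor-like set of times comes from Merlev\`ede, Peligrad and Rio \cite{MPR}; here that set has to depend on the orbit.

\medskip
{\bf Outline of the paper.} Section \ref{sec:setting} contains the assumptions and the properties of $D$. The main inequality is stated and proved in Section \ref{sec:main}. Section \ref{sec:app} applies it to large deviations, to the empirical measure and to entropy. Separately Lipschitz observables are treated in Section \ref{sec:K}. Appendix \ref{app} proves a formula for the volume of dynamical balls.

\section{Conservative sequential dynamical systems}\label{sec:setting}

\subsection{Generalities and exponential loss of memory}

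Let $M$ be a closed connected Riemannian manifold of dimension $d$ and diameter at most $1$, with normalized volume $m$. Fix $\alpha\in(0,1]$, and let $\|\cdot\|_\alpha$ be the $\alpha$-H\"older norm, including the supremum norm. Given maps $T_n:M\to M$, we write $T_n^k=T_k\circ\dots\circ T_n$, which is the identity if $k=n-1$. Our assumptions are the following.

\begin{description}
\item[(Reg)] The maps $T_n$, $n\ge1$, are bounded in $C^{1+\alpha}$.
\item[(Vol)] There are probability measures $\mu_n=h_nm$, $n\ge0$, such that $(T_n)_*\mu_{n-1}=\mu_n$ and $\sup_n\|\log h_n\|_\alpha<\infty$.
\item[(Dec)] There are $C_0>0$ and $\theta\in(0,1)$ such that for all $k,n\ge0$ and all H\"older $f,g$,
\[
\Big|\int f\cdot g\circ T_{k+1}^{k+n}\,d\mu_k-\int f\,d\mu_k\int g\,d\mu_{k+n}\Big|\le C_0\theta^n\|f\|_\alpha\|g\|_\alpha .
\]
\end{description}

The main case of (Vol) is that of volume-preserving maps. By mollification, (Dec) follows from the same property for $C^r$ observables, for any fixed $r$. When $T_n=T$ and $\mu_n=\mu$ for all $n$ and these assumptions hold, we say that $(T,\mu)$ is \emph{exponentially mixing}.

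\subsection{Blocks of maps}

For an integer $L$, set
\[
F_i=T_{(i-1)L+1}^{iL},\qquad \nu_i=\mu_{iL},\qquad \Theta=e^{\beta L},\qquad \Log=\log_\Theta .
\]
The constant $\beta\ge1$ is chosen so that every composition of at most $L$ consecutive maps $T_n$ has $C^{1+\alpha}$ norm at most $\Theta^{1/2}$. We always assume $L\ge L_0$, where $L_0$ is a large constant. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on $M$ and on the constants in the assumptions. In particular, \emph{they do not depend on $L$}.

For the sequence $(F_i)$, the rate in (Dec) is $\Theta^{-\gamma n}$ with $\gamma=|\log\theta|/\beta$. For every ball $U$ we have $\nu_{i-1}(U)\le\nu_i(F_iU)$, so $m(U)\le Cm(F_iU)$. Hence
\begin{equation}\label{eq:jac}
|\det DF_i|\ge C^{-1}\ge\Theta^{-1}.
\end{equation}
Intervals of times are intervals of integers, and $|J|$ is the cardinality of $J$.

\subsection{The linearized orbit equation}

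Let $J=[a,b]$ with $a<b$, and let $(x_j)_{j\in J}$ be an orbit, that is, $x_j=F_j(x_{j-1})$. We denote it by the same letter $x$ as its initial point. Define
\[
D_J:\bigoplus_{a\le j\le b}T_{x_j}M\to\bigoplus_{a<j\le b}T_{x_j}M,\qquad (D_Jv)_j=v_j-D_{x_{j-1}}F_j\,v_{j-1}.
\]
Both spaces carry their Euclidean norms. The operator $D_J$ is onto and $\|D_J\|\le\Theta^2$. We set
\[
\Gamma_J(x)=\|(D_JD_J^*)^{-1}\|^{1/2},\qquad V_J(x)=\tfrac12\Log\det(D_JD_J^*),
\]
and $V_J=0$ if $J$ is a single point. Thus $1/\Gamma_J$ is the smallest singular value of $D_J$.

Put $A_j=D_{x_a}F_{a+1}^j$, and let $\mathbf A$ be the column with blocks $A_j$, $a<j\le b$. Multiplying $D_J$ on the left by a unipotent matrix turns it into $(-\mathbf A\ \ I)$. As $\det(I+\mathbf A\mathbf A^*)=\det(I+\mathbf A^*\mathbf A)$, we get
\begin{equation}\label{eq:gram}
\det(D_JD_J^*)=\det\sum_{j\in J}A_j^*A_j .
\end{equation}
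This shows that $V_J$ is nonnegative and increases with $b$. By \eqref{eq:jac}, it also shows that $V_{[a-1,b]}\ge V_{[a,b]}-1$. Therefore, along a given orbit,
\begin{equation}\label{eq:V}
0\le V_{[a,b]}\le 2d(b-a),\qquad V_{J'}\le V_J+|J\setminus J'|\quad\text{for intervals }J'\subset J.
\end{equation}

Let $R\ge\Theta$, and suppose that two orbits $x,y$ stay within distance $R^{-5/\alpha}$ on $J$. After parallel transport, their operators $D_J$ differ by at most $CR^{-3}$ in norm. For such orbits,
\begin{equation}\label{eq:stab}
\Gamma_J(x)\le R\quad\Longrightarrow\quad\Gamma_J(y)\le2R .
\end{equation}

The definitions of $\Gamma_J$ and $V_J$ make sense for any sequence of $C^1$ maps. The next lemma computes the volume of dynamical balls, and says that it is insensitive to small perturbations. It is proved in Appendix \ref{app}.

\begin{Lem}\label{lem:vol}
Let $R\ge\Theta$, $r=R^{-10/\alpha}$ and $J=[a,b]$ with $2\le|J|\le R$. Let $(F_j)$ and $(F'_j)$, $a<j\le b$, be any two sequences of maps with $C^{1+\alpha}$ norms at most $\Theta$, such that $F_j$ and $F'_j$ are $r^2$-close in $C^1$. Primes refer to the second sequence. Write $x\sim y$ if the $F$-orbit $(x_j)$ of $x$ and the $F'$-orbit $(y'_j)$ of $y$ satisfy $\sum_{j\in J}\dist(x_j,y'_j)^2<r^2$. If $\Gamma_J(x)\le4R$, then
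\[
m\{y:x\sim y\}=(1+O(R^{-1}))\,\omega\,r^d\,\Theta^{-V_J(x)},
\]
where $\omega>0$ depends only on $M$. Moreover, if $x\sim y$, then $\Gamma'_J(y)/\Gamma_J(x)$ and $\Theta^{V'_J(y)-V_J(x)}$ are both $1+O(R^{-1})$.
\end{Lem}

\section{A concentration inequality}\label{sec:main}

Our main result is the following.

\begin{The}\label{th:main}
Assume {\rm (Reg)}, {\rm (Vol)} and {\rm (Dec)}. There exist $c>0$ and $p\ge2$ such that for all $n\ge1$, all $t>0$ and all functions $f_0,\dots,f_{n-1}$ with $\|f_k\|_\alpha\le1$,
\[
\mu_0\Big(\Big|\frac1n\sum_{k=0}^{n-1}\Big[f_k\circ T_1^k-\int f_k\,d\mu_k\Big]\Big|>t\Big)\le2\exp(-c\,t^pn).
\]
\end{The}

We deduce it from two propositions on the sequence $(F_i)$. They involve a constant $A\ge1$, independent of $L$, which is fixed in Lemma \ref{lem:glue} below.

\begin{Def}
Let $I_1<\dots<I_k$ be disjoint intervals of times, called \emph{segments}. Their \emph{gaps} are the numbers $\min I_{i+1}-\max I_i$. A point $x$, taken at time $0$, is \emph{adapted} to this family if for all $i<j$,
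\[
\max\{\Theta,\ |H|,\ \Gamma_H(x)\}\le\Theta^{G/A},
\]
where $H=[\min I_i,\max I_j]$ and $G$ is the largest gap of $I_i,\dots,I_j$. A finite set of times is regarded as a family of one-point segments.
\end{Def}

The first proposition says that, for upper bounds, the segments of adapted orbits may be treated as independent.

\begin{Pro}\label{pro:dec}
Let $E$ be a Borel set of points adapted to $I_1<\dots<I_k$, and let $a_i=\min I_i$. Let $E^*$ be the set of $(y_1,\dots,y_k)\in M^k$ for which there is $x\in E$ with
\[
\dist(F_{a_i+1}^jy_i,\,F_1^jx)<\Theta^{-5/\alpha}\qquad\text{for all $i$ and all }j\in I_i .
\]
Then $\nu_0(E)\le(1+C\Theta^{-1})^k\,(\nu_{a_1}\otimes\dots\otimes\nu_{a_k})(E^*)$.
\end{Pro}

The second one is deterministic, and does not use mixing.

\begin{Pro}\label{pro:sel}
There is $q\ge1$, independent of $L$, with the following property. Let $x\in M$, $N\ge1$, $\varepsilon\in(0,1/2]$, and let $\mathcal B\subset[0,N-1]$ satisfy $|\mathcal B|\ge\varepsilon N$. Then there is $\mathcal B'\subset\mathcal B$ with $|\mathcal B'|\ge\varepsilon^qN$ such that $x$ is adapted to every subset of $\mathcal B'$.
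\end{Pro}

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume $t\le2$. Set
\[
p=2q+2,\qquad \varepsilon=t/8,\qquad L=\lceil C_1t^{-q-2}\rceil,\qquad N=\lfloor n/L\rfloor,
\]
where $C_1$ is a large constant. If $n<8L/t$, then $t^pn$ is bounded and the inequality is trivial for small $c$. So assume $n\ge8L/t$. For $0\le i<N$, define
\[
\varphi_i=\sum_{j=0}^{L-1}\Big[f_{iL+j}\circ T_{iL+1}^{iL+j}-\int f_{iL+j}\,d\mu_{iL+j}\Big].
\]
Then $|\varphi_i|\le2L$, the H\"older constant of $\varphi_i$ is at most $L\Theta$, and $\int\varphi_i^2\,d\nu_i\le CL$ by (Dec).

Let $x$ belong to the event in the theorem. The last incomplete block contributes at most $2L\le tn/4$ to the sum, so $\sum_i|\varphi_i(F_1^ix)|>3tLN/4$. Hence at least $\varepsilon N$ indices $i$ satisfy $|\varphi_i(F_1^ix)|>tL/2$. By Proposition \ref{pro:sel}, $x$ is adapted to a set of $k=\lceil\varepsilon^qN\rceil$ such indices.

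Fix a set $\mathcal I\subset[0,N-1]$ of cardinality $k$. Let $E$ be the set of points $x$ that are adapted to $\mathcal I$ and satisfy $|\varphi_i(F_1^ix)|>tL/2$ for all $i\in\mathcal I$. For large $C_1$ we have $L\Theta^{-4}\le tL/4$, so
\[
E^*\subset\prod_{i\in\mathcal I}\{|\varphi_i|>tL/4\}.
\]
Proposition \ref{pro:dec} and Chebyshev's inequality give $\nu_0(E)\le(C/(t^2L))^k$. There are at most $(eN/k)^k\le(e\varepsilon^{-q})^k$ choices of $\mathcal I$. The probability to be estimated is therefore at most
\[
\Big(\frac{C}{t^{q+2}L}\Big)^k\le e^{-k},
\]
provided $C_1$ is large. Finally, $k\ge\varepsilon^qn/(2L)\ge c\,t^{2q+2}n$.
\end{proof}

The rest of the section contains the proofs of the two propositions.

\subsection{Decoupling}

We start with the case of a single gap.

\begin{Lem}\label{lem:glue}
There is $A\ge1$ such that the following holds. Let $R\ge\Theta$ and $r=R^{-10/\alpha}$. Let $a\le k<k'\le b$ and $J=[a,b]$, with $|J|\le R$ and $k'-k\ge A\Log R$. Let $E$ be a Borel set of initial points at time $a$ on which $\Gamma_J\le2R$. Let $\widetilde E$ be the set of pairs $(y,z)$ for which there is $x\in E$ with
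\[
\dist(F_{a+1}^jy,F_{a+1}^jx)<r\ \ (a\le j\le k),\qquad \dist(F_{k'+1}^jz,F_{a+1}^jx)<r\ \ (k'\le j\le b).
\]
Then $\nu_a(E)\le(1+CR^{-1})\,(\nu_a\otimes\nu_{k'})(\widetilde E)$.
\end{Lem}

\begin{proof}
We perturb the orbit at random at both ends of the gap. Embed $M$ in some $\mathbb R^{e}$, and let $\pi$ be the nearest point projection of a tubular neighborhood onto $M$. For small $\xi\in\mathbb R^e$, the map $\tau_\xi(u)=\pi(u+\xi)$ is a diffeomorphism of $M$, at $C^2$ distance $O(|\xi|)$ from the identity.

Put $\sigma=R^{-30/\alpha^2}$. Let $\xi,\zeta$ be independent random vectors with density $\sigma^{-e}\psi(\cdot/\sigma)$, where $\psi$ is a fixed smooth probability density supported in the unit ball. The law of $\tau_\xi(u)$ has a density $\rho(u,\cdot)$ with respect to $m$, obtained by integrating along the fibers of $\pi$. The kernel $\rho$ has Lipschitz norm $O(\sigma^{-d-1})$ and vanishes when its arguments are more than $C\sigma$ apart. Since $\tau_\xi$ has Jacobian $1+O(\sigma)$, we also have $\int\rho(u,z)\,dm(u)=1+O(\sigma)$.

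Fix $\xi,\zeta$. Define $(F'_j)$ from $(F_j)$ by inserting $\tau_\xi$ before $F_{k+1}$ and $\tau_\zeta$ after $F_{k'}$. Lemma \ref{lem:vol} applies to these two sequences, in either order. Let $E'$ be the set of $y$ such that $x\sim y$ for some $x\in E$. For such a pair we have $\Gamma'_J(y)\le4R$, and the densities of $\nu_a$ at $x$ and $y$ have ratio $1+O(r^\alpha)$. Write $h$ for this density. Up to factors $1+O(R^{-1})$,
\begin{align*}
\omega r^d\,\nu_a(E)&=\iint_{x\in E,\ x\sim y}h(x)\,\Theta^{V_J(x)}\,dm(y)\,dm(x)\\
&=\iint_{x\in E,\ x\sim y}h(y)\,\Theta^{V'_J(y)}\,dm(x)\,dm(y)\ \le\ \omega r^d\,\nu_a(E').
\end{align*}
If $y\in E'$, then $(y,y'_{k'})\in\widetilde E$, where $y'_{k'}=\tau_\zeta F_{k+1}^{k'}\tau_\xi F_{a+1}^ky$. Averaging over $\xi$ and $\zeta$, we obtain
\[
\nu_a(E)\le(1+CR^{-1})\,\mathbb P\big((y,y'_{k'})\in\widetilde E\big),
\]
where $y$ has law $\nu_a$ and is independent of $(\xi,\zeta)$.

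It remains to bound the conditional law of $y'_{k'}$ given $y$. With $u=F_{a+1}^ky$, its density with respect to $m$ at a point $z$ is
\[
\int\rho(u,v)\,\rho(F_{k+1}^{k'}v,z)\,dm(v)=\int\frac{\rho(u,\cdot)}{h_{kL}}\cdot\rho(\cdot,z)\circ F_{k+1}^{k'}\,d\nu_k .
\]
By (Dec), this is at most
\[
\int\rho(\cdot,z)\,d\nu_{k'}+C\sigma^{-2d-2}R^{-\gamma A}\le(1+CR^{-1})\,h_{k'L}(z),
\]
as soon as $\gamma A\ge1+60(d+1)/\alpha^2$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:dec}]
We may assume that $E$ is nonempty. Split the family of segments at one of its largest gaps, and repeat in each of the two groups until only single segments remain. This produces a binary tree of groups. We identify a group with its convex hull $H$.

Put $R_H=\Theta^{G/A}$ if the largest gap of $H$ is $G$, and $R_H=\Theta$ if $H$ is a single segment. Then $R_H\le R_{H'}$ whenever $H\subset H'$. Define
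\[
s_H=s_0+\sum_{H'\supsetneq H}R_{H'}^{-10/\alpha},\qquad s_0=\tfrac12\min_HR_H^{-5/\alpha},
\]
where the sum runs over the ancestors of $H$ in the tree. The numbers $|H'|\le R_{H'}$ are distinct integers, all at least $2$. Therefore
\begin{equation}\label{eq:s}
s_H\le s_0+R_H^{-5/\alpha}\sum_{j\ge2}j^{-5}\le R_H^{-5/\alpha}.
\end{equation}

At any stage of the splitting, the segments are partitioned into a collection $\mathcal P$ of groups. Let $E_{\mathcal P}$ be the set of $(y_H)_{H\in\mathcal P}$ for which there is $x\in E$ with the following property: for every $H\in\mathcal P$, the orbit of $y_H$ started at time $\min H$ stays at distance less than $s_H$ from that of $x$ on $H$. This set is open. Let $m_{\mathcal P}$ be its measure for $\bigotimes_{H\in\mathcal P}\nu_{\min H}$.

At the first stage, $\nu_0(E)\le m_{\mathcal P}$, because $F_1^{a_1}$ sends $\nu_0$ to $\nu_{a_1}$. Suppose that $\mathcal P'$ is obtained from $\mathcal P$ by splitting $H$. By \eqref{eq:s} and \eqref{eq:stab}, we have $\Gamma_H\le2R_H$ on every section of $E_{\mathcal P}$ in the variable $y_H$. We apply Lemma \ref{lem:glue} with $R=R_H$ to each section and integrate over the other variables. This gives
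\[
m_{\mathcal P}\le(1+C\Theta^{-1})\,m_{\mathcal P'}.
\]
After $k-1$ splittings, $E_{\mathcal P}\subset E^*$ by \eqref{eq:s}.
\end{proof}

\subsection{Selection of times}

Fix an orbit on $[0,N]$. We call $l\in[1,N]$ the \emph{link} between the times $l-1$ and $l$. The links of $J=[a,b]$ are thus the elements of $[a+1,b]$. The next lemma assigns to each link the cost of decoupling across it. Its third assertion is used only in Sections \ref{sec:app} and \ref{sec:K}. For an integer $B\ge1$, put
\[
\Delta_B=\sum_{0\le i<\lfloor N/B\rfloor}V_{[iB,(i+1)B-1]}-V_{[0,N]} .
\]

\begin{Lem}\label{lem:w}
For every orbit on $[0,N]$, there are weights $1\le w_l\le CN$, $l\in[1,N]$, with the following properties.
\begin{enumerate}
\item If $J\subset[0,N]$ has at least one link and $W$ is the largest weight of its links, then $\max\{|J|,\Gamma_J\}\le\Theta^W$.
\item For every interval $U$ of links and every $t>0$, we have $\sum_{l\in U,\ w_l\le t}w_l\le C(|U|+t)$.
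\item If $N\ge B^2$ and $w_*=(4d+8)B^2$, then $\sum_{w_l>w_*}w_l\le C(\Delta_B^++N/B)$.
\end{enumerate}
\end{Lem}

\begin{proof}
The blocks of rows of $D_{[0,N]}$ are indexed by the links. For a set $S$ of links, let $D_S$ consist of the corresponding rows, and put
\[
\mathcal V(S)=\tfrac12\Log\det(D_SD_S^*),\qquad \mathcal V(\emptyset)=0.
\]
Removing the links outside $S$ breaks $[0,N]$ into intervals $J$. The matrix $D_SD_S^*$ is block diagonal accordingly, so $\mathcal V(S)$ is the sum of the $V_J$. In particular, $0\le\mathcal V(S)\le2dN$.

For $l\in S$, project the $d$ rows indexed by $l$ onto the orthogonal complement of the other rows of $D_S$, and let $Q_l(S)$ be the Gram matrix of the projections. This is a Schur complement in $D_SD_S^*$. Hence $Q_l(S)^{-1}$ is the $l$-th diagonal block of $(D_SD_S^*)^{-1}$, and
\[
\gain_l(S):=\mathcal V(S\setminus\{l\})-\mathcal V(S)=-\tfrac12\Log\det Q_l(S).
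\]
As a quadratic form, $Q_l(S)$ is at most $\Theta^4I$ and decreases when $S$ grows. Consequently $\gain_l(S)$ \emph{increases with $S$}, and
\begin{equation}\label{eq:gain}
\gain_l(S)\ge-2d,\qquad\|Q_l(S)^{-1}\|\le\Theta^{4d-4+2\gain_l(S)}.
\end{equation}

Starting from $S_0=[1,N]$, remove the links one at a time, always choosing a link with the largest gain. Let $u_l\in[-2d,2dN]$ be the gain of $l$ at the moment of its removal. The successive gains form a nonincreasing sequence. Let $s(l)$ be the exponent of $2$ in $l$. We define
\[
w_l=2\big(u_l+2d+2+s(l)\big).
\]

(1) Let $S_J$ be the set of links of $J$, and $l_0$ the first of them to be removed. Just before this removal, the current set $S$ contains $S_J$. So for all $l\in S_J$,
\[
\gain_l(S_J)\le\gain_l(S)\le u_{l_0}.
\]
Bounding the norm of $(D_JD_J^*)^{-1}$ by its trace and using \eqref{eq:gain}, we get
\[
\Gamma_J^2\le|J|\,\Theta^{4d+2u_{l_0}}\le|J|\,\Theta^{W}.
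\]
Also, $|J|\le2^{1+\max_{S_J}s}\le\Theta^{W}$. This proves (1).

(2) Let $l_1,l_2,\dots$ be the elements of $U=[l_-,l_+]$ in their order of removal. By monotonicity, $u_{l_i}\le\gain_{l_i}(S_0\setminus\{l_1,\dots,l_{i-1}\})$. These upper bounds telescope, so by \eqref{eq:V},
\begin{align*}
\sum_{i\ge2}u_{l_i}&\le\mathcal V(S_0\setminus U)-\mathcal V(S_0\setminus\{l_1\})\\
&=V_{[0,l_--1]}+V_{[l_+,N]}-V_{[0,l_1-1]}-V_{[l_1,N]}\le|U|.
\end{align*}
Moreover $\sum_Us\le|U|+\max_Us$, since $U$ contains at most $2^{-j}|U|+1$ multiples of $2^j$. Thus each of the nonnegative sequences $u_l+2d$ and $s(l)$ has sum at most $C|U|$ over $U$, once a single term is omitted. If the omitted term has an index with $w_l\le t$, then it is at most $t$. This proves (2).

(3) The links with $u_l>B^2$ are removed first. Let $S$ be the set that remains after them. Their gains add up to $\mathcal V(S)-V_{[0,N]}\le2dN$, so there are at most $2dN/B^2$ of them.

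Now remove from $S$ the multiples of $B$. By \eqref{eq:gain}, this lowers $\mathcal V$ by at most $2dN/B$. The resulting intervals are intact blocks $[iB,(i+1)B-1]$, together with pieces of at most $2dN/B^2+1$ other blocks. Each of the latter blocks contributes at most $2dB$. Hence
\[
\sum_{u_l>B^2}u_l=\mathcal V(S)-V_{[0,N]}\le\Delta_B+CN/B .
\]
We also have $\sum_{s(l)>B^2}s(l)\le CN/B$. Finally, $w_l>w_*$ implies that $\max\{u_l,s(l)\}>B^2$ and $w_l\le(4d+8)\max\{u_l,s(l)\}$.
\end{proof}

To each link we attach its \emph{zone}
\[
Z_l=[l-z_l,\ l+z_l-1]\subset\mathbb Z,\qquad z_l=\lceil Aw_l\rceil .
\]
The zones may cover every time, so we cannot simply discard them. We use instead the fact that they overlap little.

\begin{proof}[Proof of Proposition \ref{pro:sel}]
If $Z_l$ is contained in an interval $U$, then $l\in U$ and $w_l\le|U|$. So Lemma \ref{lem:w}(2) gives the Carleson condition
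\begin{equation}\label{eq:carl}
\sum_{l:\ Z_l\subset U}|Z_l|\le C_2|U|\qquad\text{for every interval }U.
\end{equation}
All the zones lie in an interval of length $CN$, and so $\sum_l|Z_l|\le CN$.

Let $\kappa_i$ be the number of links $l$ with $i\in Z_l$. We show that $\kappa_i$ has exponential tails, as in the John--Nirenberg inequality. Order the links by decreasing length of their zones, breaking ties arbitrarily. If a zone meets an earlier zone $Z$, it lies in the interval $3Z$ with the same center and three times the length. For $j\ge1$, we sum over $j$-tuples of links listed in this order and apply \eqref{eq:carl} $j-1$ times:
\[
\sum_i\binom{\kappa_i}{j}=\sum_{l_1,\dots,l_j}|Z_{l_1}\cap\dots\cap Z_{l_j}|\le(3C_2)^{j-1}\sum_l|Z_l|\le(3C_2)^{j-1}CN .
\]
With $\lambda=1+1/(6C_2)$, the binomial formula yields $\sum_{i=0}^{N-1}\lambda^{\kappa_i}\le C_3N$. By Markov's inequality, at least $\varepsilon N/2$ elements of $\mathcal B$ satisfy
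\[
\kappa_i\le\log(2C_3/\varepsilon)/\log\lambda .
\]

Independently for each link $l$, erase either the left half $[l-z_l,l-1]$ or the right half $[l,l+z_l-1]$ of its zone, with equal probabilities. The time $i$ survives with probability $2^{-\kappa_i}$. For a suitable constant $q$, the expected number of survivors in $\mathcal B$ is therefore at least $\varepsilon^qN$. Fix an outcome with at least this many survivors in $\mathcal B$, and let $\mathcal B'$ be their set.

If two surviving times $i<i'$ satisfy $i<l\le i'$, then a whole half of $Z_l$ lies between them, so $i'-i\ge Aw_l$. Now take any subset of $\mathcal B'$, and the hull $H$ of two or more consecutive elements of it. The heaviest link of $H$, of weight $W$ say, lies in a gap of length at least $AW$. By Lemma \ref{lem:w}(1), $x$ is adapted to the subset.
\end{proof}

This completes the proof of Theorem \ref{th:main}.

\section{Applications}\label{sec:app}

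\subsection{Large deviations for ergodic sums}

Approximating a continuous function uniformly by H\"older ones, we obtain the following from Theorem \ref{th:main}.

\begin{Pro}\label{pro:ld}
Let $(T,\mu)$ be exponentially mixing. For every continuous $f$ and every $t>0$, there is $c>0$ such that for all $n\ge1$,
\[
\mu\Big(\Big|\frac1n\sum_{k=0}^{n-1}f\circ T^k-\int f\,d\mu\Big|>t\Big)\le2e^{-cn}.
\]
\end{Pro}

The same holds, up to the value of the prefactor, for time averages along an exponentially mixing conservative flow $(\phi_s)$. It suffices to apply the proposition to $\phi_1$ and $\int_0^1f\circ\phi_s\,ds$.

\subsection{Empirical measure}

Let $\kappa(\nu,\nu')$ be the Kantorovich distance, that is, the supremum of $\int f\,d\nu-\int f\,d\nu'$ over $1$-Lipschitz functions $f$. Set $\mathcal E_n(x)=\frac1n\sum_{k<n}\delta_{T_1^kx}$ and $\bar\mu_n=\frac1n\sum_{k<n}\mu_k$.

\begin{Pro}
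Under the assumptions of Theorem \ref{th:main}, there is $c>0$ such that for all $t>0$ and $n\ge1$,
\[
\mu_0\big(\kappa(\mathcal E_n,\bar\mu_n)>t\big)\le2\exp(-c\,t^{p+d}n).
\]
\end{Pro}

\begin{proof}
We may assume $t\le1$. The $1$-Lipschitz functions vanishing at a given point have a $t/4$-net of cardinality $\exp(Ct^{-d})$ in the uniform norm. By Theorem \ref{th:main}, the probability is at most $2\exp(Ct^{-d}-c't^pn)$ for some $c'>0$. This gives the claim if $t^{p+d}n\ge2C/c'$. Otherwise the claim is trivial for small $c$.
\end{proof}

\subsection{Entropy and Lyapunov exponents}

Let $(T,\mu)$ be exponentially mixing. For an ergodic invariant measure $\nu$, let $h(\nu)$ be its entropy and $\chi(\nu)$ the sum of its positive Lyapunov exponents, counted with multiplicity. Write $\|{\wedge}P\|=\max_{0\le k\le d}\|{\wedge^k}P\|$ for a linear map $P$. We have
\begin{equation}\label{eq:os}
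V_{[0,N]}\ge\Log\|{\wedge}DT^{NL}\|,\qquad \frac{V_{[0,N]}}N\to\frac{\chi(\nu)}\beta\quad\nu\text{-a.e. and in }L^1(\nu).
\end{equation}
The inequality follows from \eqref{eq:gram} by keeping only the first and last terms of the sum. With Oseledets' theorem, it gives the lower bound on the limit. The upper bound follows from Hadamard's inequality, applied to \eqref{eq:gram} in a basis adapted to the Oseledets filtration.

Ruelle's inequality states that $h(\nu)\le\chi(\nu)$. We show that it is strict for every $\nu\ne\mu$, with a polynomial margin. Such effective uniqueness statements are known for symbolic systems; see \cite{Kad,CK}. The passage from large deviations to entropy follows the scheme of \cite{Y}.

\begin{Pro}
Let $(T,\mu)$ be exponentially mixing. There is $c>0$ such that every ergodic invariant probability measure $\nu$ satisfies
\[
h(\nu)\le\chi(\nu)-c\,\kappa(\nu,\mu)^p .
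\]
\end{Pro}

\begin{proof}
Assume $\nu\ne\mu$, and take a $1$-Lipschitz function $f$ with $\|f\|_\alpha\le2$ and $\int f\,d\nu-\int f\,d\mu=\kappa(\nu,\mu)$. Fix $L=L_0$ and a small $\eta>0$, and let $n=NL$.

By \eqref{eq:os}, we can fix $B\ge1/\eta$ such that $\int\Delta_B\,d\nu\le\eta N$ for large $N$. By \eqref{eq:gain} and \eqref{eq:V}, we have $\Delta_B\ge-CN/B$ for large $N$. Hence $\int\Delta_B^+\,d\nu\le C\eta N$. We combine this with parts (1) and (3) of Lemma \ref{lem:w}, with \eqref{eq:os} and with the ergodic theorem. For large $N$, we get a set $X$ with $\nu(X)\ge1/2$ on which
\[
\Gamma_{[0,N]}\le R:=e^{C\eta n},\qquad\Theta^{V_{[0,N]}}\le e^{(\chi(\nu)+\eta)n},\qquad\frac1n\sum_{k<n}f\circ T^k\ge\int f\,d\nu-\eta .
\]
By Katok's entropy formula \cite{Ka}, there is $\delta>0$ such that, for large $n$, every set of $\nu$-measure at least $1/2$ contains an $(n,\delta)$-separated set with at least $e^{(h(\nu)-\eta)n}$ points. Choose such a set in $X$.

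Apply Lemma \ref{lem:vol} with $F'=F$ at each of its points $x$. The set $\{y:x\sim y\}$ has $\mu$-measure at least $e^{-(\chi(\nu)+C\eta)n}$. The $T$-orbit of any of its points stays within $\Theta R^{-10/\alpha}$ of that of $x$ up to time $n$. For large $n$, these sets are thus disjoint, and on them the average of $f$ exceeds $\int f\,d\mu+\kappa(\nu,\mu)-3\eta$. Theorem \ref{th:main} gives
\[
e^{(h(\nu)-\chi(\nu)-C\eta)n}\le2\exp\big(-c\,(\kappa(\nu,\mu)-3\eta)^pn\big).
\]
Let $n\to\infty$, and then $\eta\to0$.
\end{proof}

\section{Separately Lipschitz observables}\label{sec:K}

For $K:M^n\to\mathbb R$, let $\lip_j(K)$ be the Lipschitz constant of $K$ in its $j$-th variable, the others being fixed. We write $K(x)$ for $K(x,Tx,\dots,T^{n-1}x)$. To control such a function, we need to decouple almost all of the orbit, and not just a positive proportion of it. This is possible when volumes grow at their typical rate.

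\begin{The}\label{th:K}
Let $(T,\mu)$ be exponentially mixing and $\chi=\chi(\mu)$. For every $\varepsilon>0$, there are $\delta,c_\varepsilon,C_\varepsilon>0$ such that for all $n\ge1$ and all $K:M^n\to\mathbb R$ with $\lip_j(K)\le1$ for every $j$,
\[
\mu\Big(\Big|K-\int K\,d\mu\Big|>\varepsilon n\Big)\le C_\varepsilon e^{-c_\varepsilon n}+\mu\big(\|{\wedge}DT^n\|<e^{(\chi-\delta)n}\big).
\]
\end{The}

The last term does not depend on $K$, and it tends to $0$ by Oseledets' theorem. It is exponentially small whenever there is a continuous invariant subbundle $\mathcal U$ with $\int\log|\det DT|_{\mathcal U}|\,d\mu=\chi$, by Proposition \ref{pro:ld}. This is the case if $T$ has a dominated splitting with nonnegative exponents on one side and nonpositive exponents on the other.

\begin{proof}
We fix a small $\eta>0$ and a large $L$, both depending on $\varepsilon$. It is enough to consider large $n$. Let $N=\lfloor n/L\rfloor$. By \eqref{eq:os}, we can choose $B\ge1/\eta$ with $\int V_{[0,B-1]}\,d\mu\le B(\chi/\beta+\eta)$. Set $\mathcal G=\{\Delta_B\le3\eta N\}$.

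The function $V_{[0,B-1]}$ is H\"older. By Theorem \ref{th:main}, the sum over blocks in $\Delta_B$ is at most $N(\chi/\beta+2\eta)$ outside a set of exponentially small measure. Put $\delta=\beta\eta/2$. By \eqref{eq:os}, the inequality $\|{\wedge}DT^n\|\ge e^{(\chi-\delta)n}$ implies $V_{[0,N]}\ge N(\chi/\beta-\eta)$. So $\mu(\mathcal G^c)$ is bounded by an expression of the form stated in the theorem.

Let $x\in\mathcal G$, and call a link \emph{heavy} if $w_l>w_*=(4d+8)B^2$. By Lemma \ref{lem:w}(3), the heavy links have total weight at most $C\eta N$. Their number is thus at most $C\eta N/w_*$. Put
\[
G=\lceil Aw_*\rceil,\quad \ell=\lceil G/\sqrt\eta\rceil,\quad P=\lfloor N/\ell\rfloor,\quad I_i=[i\ell,(i+1)\ell-G]\quad(0\le i<P).
\]
Discard the segments $I_i$ that meet the zone of a heavy link. Their number is at most
\[
\sum_{l\text{ heavy}}\big(|Z_l|/\ell+2\big)\le C\sqrt\eta\,P .
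\]
In the remaining family, every gap is at least $Aw_*$. Moreover, a heavy link $l$ in the hull of the family lies in a gap of length at least $Aw_l$. By Lemma \ref{lem:w}(1), $x$ is adapted to this family. As $x$ varies, at most $e^{\eta'P}$ families occur, where $\eta'\to0$ as $\eta\to0$.

Define $\widehat K(y_0,\dots,y_{P-1})$ by evaluating $K$ on the concatenation of the orbit pieces $(y_i,\dots,T^{\ell L-1}y_i)$, the remaining variables being fixed arbitrarily. Changing one $y_i$ changes $\widehat K$ by at most $\ell L\le n/P$. Under $\mu^{\otimes P}$, McDiarmid's inequality \cite{McD} gives
\[
\mu^{\otimes P}\big(|\widehat K-\E\widehat K|>\varepsilon n/8\big)\le2e^{-\varepsilon^2P/32}.
\]
Suppose that the $y_i$ follow $x$ on the segments that were kept, in the sense of Proposition \ref{pro:dec}. Then
\[
|\widehat K(y_0,\dots,y_{P-1})-K(x)|\le C(\sqrt\eta+\Theta^{-4})\,n\le\varepsilon n/8,
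\]
if $\eta$ is small and $L$ is large. We apply Proposition \ref{pro:dec} to each possible family, leaving free the variables of the discarded segments. This yields
\[
\mu\big(\mathcal G\cap\{|K-\E\widehat K|>\varepsilon n/4\}\big)\le e^{\eta'P}(1+C\Theta^{-1})^P\cdot2e^{-\varepsilon^2P/32}\le2e^{-\varepsilon^2P/64},
\]
again for small $\eta$ and large $L$. Finally, $|K-\E\widehat K|\le n$ everywhere and $\mu(\mathcal G^c)\to0$. Hence $|\int K\,d\mu-\E\widehat K|\le\varepsilon n/2$ for large $n$, uniformly in $K$, and the theorem follows.
\end{proof}

\appendix

\section{Proof of the formula for the volume of dynamical balls}\label{app}

We prove Lemma \ref{lem:vol}. Let $D=D_J(x)$, and use normal coordinates centered at the points $x_j$. For $v=(v_j)_{j\in J}$ with Euclidean norm $\|v\|\le2r$, set
\[
\Phi(v)=\big(v_j-F'_j(v_{j-1})\big)_{a<j\le b}.
\]
The $F'$-orbits of the points $y$ with $x\sim y$ are exactly the zeros of $\Phi$ with $\|v\|<r$. The assumptions give
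\[
\|\Phi(0)\|\le C|J|^{1/2}r^2\le CR^{-8}r,\qquad\|D\Phi(v)-D\|\le CR^{-8}.
\]
The second bound loses no factor $|J|$, because $D\Phi(v)-D$ has at most one nonzero block in each row and each column of blocks.

Let $\Pi$ be the orthogonal projection onto $\ker D$, a space of dimension $d$. Put $\Psi=(\Phi,\Pi)$ and $\Psi_0=(D,\Pi)$. The linear map $\Psi_0$ is invertible, with
\[
\|\Psi_0^{-1}\|\le4R,\qquad|\det\Psi_0|=\det(DD^*)^{1/2}=\Theta^{V_J(x)} .
\]
So $\Xi=\Psi_0^{-1}\circ\Psi$ satisfies $\|D\Xi-I\|\le CR^{-7}$ and $\|\Xi(v)-v\|\le CR^{-7}r$. By the contraction principle, $\Xi$ is injective, and the image of $\{\|v\|<r\}$ lies between the balls of radii $(1\pm CR^{-7})r$ centered at $0$.

Now $\Phi(v)=0$ if and only if $\Xi(v)\in\ker D$, and in that case $\Xi(v)=\Pi v$. Thus $\Pi$ maps the zeros of $\Phi$ in $\{\|v\|<r\}$ bijectively onto a subset of $\ker D$ lying between the $d$-dimensional balls of radii $(1\pm CR^{-7})r$.

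These zeros are parametrized by their first coordinate $v_a$. The map $v\mapsto(\Phi(v),v_a)$ is triangular, with Jacobian $1$ in absolute value. Therefore, on the zero set, the map $v_a\mapsto\Pi v$ has Jacobian
\[
|\det D\Psi(v)|=\Theta^{V_J(x)}\,(1+O(R^{-7}))^{d|J|}=\Theta^{V_J(x)}\,(1+O(R^{-6})).
\]
The change of variables formula gives the first assertion, since the Riemannian volume has density $1+O(r)$ in normal coordinates.

If $x\sim y$, then after parallel transport $D'_J(y)$ differs from $D$ by at most $CR^{-8}$ in norm. The operator $D$ has at most $dR$ singular values, all at least $1/(4R)$. Each of them is therefore multiplied by $1+O(R^{-7})$, and the second assertion follows. \qed

\end{document}
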